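\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Uniqueness of cylindrical equator tangent maps}
\author{Claude}
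\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider stationary harmonic maps into a round sphere $\Sph^k$ near a point where one tangent map is the equator map $(x,y)\mapsto(x/|x|,0)$ on $\R^j\times\R^l$, $j\ge7$. We show that this tangent map is unique, for all $l$ and $k$. The main case is $j=7$, $k\ge7$. There the equator map has the largest singular set allowed for a minimizer, and it carries non-integrable Jacobi fields. We also determine the possible rates: at scale $\rho$, the distance to the tangent map is either bounded by a power of $\rho$ or comparable to $|\log\rho|^{-2}$, and the second alternative occurs. At infinity the convergence always has a power rate.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Tangent maps with non-isolated singularities}
Let $\Omega\subset\R^n$ be open. A map $u\in H^1_{loc}(\Omega,\Sph^k)$ is a \emph{stationary harmonic map} if $\Delta u+|Du|^2u=0$ weakly and
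\begin{equation}\label{eq:stationary}
 \int |Du|^2\dv Y-2\sum_{a,b}(\partial_au\cdot\partial_bu)\,\partial_aY^b=0
 \qquad\forall\, Y\in C_0^\infty(\Omega,\R^n).
\end{equation}
Suppose that $0\in\Omega$ and write $u_\rho=u(\rho\,\cdot)$. By a \emph{tangent map} at $0$ we mean a strong $H^1(B_1)$ limit of $u_{\rho_i}$ for some sequence $\rho_i\to0$. Weak limits are automatically strong if $u$ is energy minimizing \cite{SU82}, or if $u$ is stable and $k\ge3$ \cite{HW99}.

It is a long-standing problem whether the tangent map can depend on the sequence. For minimizers into analytic targets, Simon \cite{Sim83} proved that it cannot, provided that one tangent map is smooth outside the origin; see \cite{CP25} for another approach. White \cite{Whi92} found counterexamples with smooth targets. Much less is known when the tangent map has a non-isolated singularity. The general results of Simon \cite{Sim95} and of Naber and Valtorta \cite{NV17} describe the singular set only at almost every point. For the target $\Sph^2$, finer results are given in \cite{HL90,HR26}.

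For spheres of high dimension, the basic singularities are the following.

\begin{definition}
Let $j\ge7$, $l\ge1$, $k\ge j-1$ and $n=j+l$. The \emph{cylindrical equator map} is
\[
 \Phi\colon\R^j\times\R^l\to\Sph^k\subset\R^j\times\R^{k+1-j},\qquad
 \Phi(x,y)=\Big(\frac{x}{|x|},0\Big).
\]
We denote by $\cO$ its orbit under the group $G=O(k+1)\times O(n)$.
\end{definition}

The map $\Phi$ is energy minimizing \cite{JK83,SU84}. By a theorem of Li \cite{Li26}, which completes earlier work in \cite{SU84,LW06}, the singular set of a stable stationary map into $\Sph^k$, $k\ge7$, has codimension at least seven. The map $\Phi$ with $j=7$ attains this bound. Exactly in this case, $\Phi$ has Jacobi fields of degree zero that do not come from rotations:
\begin{equation}\label{eq:phi}
 \varphi_p(x,y)=\frac{p(y)}{|x|^2}-\frac{\Delta p}{6},
\end{equation}
where $p\colon\R^l\to\{0\}\times\R^{k-6}$ is a homogeneous quadratic polynomial. These fields are unbounded and, as we shall see, not integrable. Since the link of $\Phi$ is singular, the analytic \L ojasiewicz inequality of \cite{Sim83} does not apply.

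A similar difficulty arises for minimal hypersurfaces. Simon's uniqueness theorem for cylindrical cones \cite{Sim94} does not cover the cylinder over the Simons cone $C_{3,3}$. Sz\'ekelyhidi \cite{Sze20} settled the case of $C_{3,3}\times\R$ by a gluing construction together with barriers from the Hardt--Simon foliation. The cones $C_{3,3}\times\R^l$ were treated very recently in \cite{UT26,CS26}. In our setting the fields \eqref{eq:phi} are vector-valued, and the equation is a system with no comparison principle.

Our main result solves the uniqueness problem for all cylindrical equator maps. No minimality or stability is assumed.

\begin{theorem}\label{thm:main}
Let $u$ be a stationary harmonic map into $\Sph^k$ which has $\Phi$ as a tangent map at $0$. Then $u_\rho\to\Phi$ in $H^1(B_1)$ as $\rho\to0$. Moreover, there is $\alpha=\alpha(j,l,k)>0$ such that one of the following holds for all small $\rho$, with constants $c,C>0$ depending on $u$:
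\begin{enumerate}
 \item[(i)] $\norm{u_\rho-\Phi}_{H^1(B_1)}\le C\rho^\alpha$;
 \item[(ii)] $j=7$, $k\ge7$, and $c\,|\log\rho|^{-2}\le\norm{u_\rho-\Phi}_{H^1(B_1)}\le C|\log\rho|^{-2}$.
\end{enumerate}
\end{theorem}

The logarithmic upper bound is locally uniform in the base point, which has the following consequence.

\begin{corollary}\label{cor:C1}
Let $u$ be a stationary harmonic map into $\Sph^k$, and let $\Sigma$ be the set of points at which some tangent map belongs to $\cO$. Near each of its points, $\Sigma$ is a closed subset of an $l$-dimensional $C^1$ submanifold.
\end{corollary}

\subsection{Slow convergence and tangent maps at infinity}
Logarithmic rates at isolated singularities go back to Adams and Simon \cite{AS88}. In our case they are caused by the factor $\R^l$.

\begin{theorem}\label{thm:example}
For $j=7$ and all $l\ge1$, $k\ge7$, there is a stationary harmonic map for which alternative \emph{(ii)} of Theorem~\ref{thm:main} holds.
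\end{theorem}

At large scales the slow alternative disappears.

\begin{theorem}\label{thm:infinity}
Let $u\colon\R^n\to\Sph^k$ be a stationary harmonic map such that $u_{\rho_i}\to\Phi$ in $H^1(B_1)$ for some $\rho_i\to\infty$. Then $\norm{u_\rho-\Phi}_{H^1(B_1)}\le C\rho^{-\alpha}$ for all $\rho\ge1$, where $\alpha=\alpha(j,l,k)>0$.
\end{theorem}

\subsection{Ideas of the proof}
If $u$ and $\Phi$ both take values in the unit sphere, then $2\Phi\cdot(u-\Phi)=-|u-\Phi|^2$. As a result, the difference of their energies is \emph{exactly} a quadratic form in $u-\Phi$, namely that of the scalar Schr\"odinger operator $-\Delta-|D\Phi|^2$. This classical identity is used in \cite[Lemma~5.5]{Vin25} to show that stable maps into the Hilbert sphere are minimizing. It requires no pointwise closeness, so it remains valid near $\{x=0\}$, where linearization fails.

We combine it with a second exact identity. Following Simon \cite{Sim93,Sim95}, we test stationarity with a dilation in the variable $x$ alone. The result is again a quadratic form in $u-\Phi$. For $j\ge7$, Hardy's inequality makes both forms coercive near $\{x=0\}$.

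On an annulus, write $u=\Phi+\varphi_p+f$. Let $\tau$ be the size of $\varphi_p$, let $F$ be the $H^1$ norm of $f$, and let $\delta$ be the $L^2$ norm of the radial derivative of $u$. The second identity gives $F^2\lesssim\delta^2+\delta\tau$. On the other hand, $u$ is bounded, so $f$ has to cancel $\varphi_p$ where $|x|\lesssim\sqrt\tau$. This forces $F^2\gtrsim\tau^{5/2}$. The two bounds give $F^2\lesssim\delta^{5/3}$, which by the first identity is a \L ojasiewicz inequality.

The idea that an obstruction at the singular set can replace analyticity is due to Sz\'ekelyhidi \cite{Sze20}. Here the exact identities allow us to detect the obstruction without describing $u$ near $\{x=0\}$.

\subsection{Discussion on other tangent maps}
We do not classify tangent maps, and the uniqueness problem for a general tangent map with singular link remains open. Our argument uses the explicit Jacobi fields of $\Phi$. In particular, it uses that $\tau^{5/2}$ dominates the cubic error terms.

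\begin{question}
Is every energy minimizing tangent map $(x,y)\mapsto\psi(x/|x|)$ into a round sphere, with $\psi$ smooth, unique whenever it occurs?
\end{question}

The basic example in Theorem~\ref{thm:example} minimizes energy in a class of equivariant maps. We do not prove that it minimizes among all maps.

\section{Preliminaries}
Unless stated otherwise, $c$ and $C$ are positive constants depending only on $j,l,k$. We write $S=\Sph^{n-1}$, and $\norm{\cdot}$, $\langle\cdot,\cdot\rangle$ refer to $L^2(S)$. Functions on $S$ are identified with their extensions of degree zero, so the gradient on $S$ splits as $\nabla=(\nabla_x,\nabla_y)$. On $S$ we set
\[
 s=|x|,\qquad V_0=|\nabla\Phi|^2=\frac{j-1}{s^2}.
\]
Near $\{s=0\}$ the volume element is comparable to $s^{j-1}ds$ times that of $\Sph^{j-1}\times\Sph^{l-1}$. The set $\{s=0\}$ has zero capacity, so $C_0^\infty(\{s>0\})$ is dense in $H^1(S)$.

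\subsection{Stationary maps in cylindrical coordinates}
We use two standard facts about stationary harmonic maps into $\Sph^k$. The first is the small energy theorem \cite{Eva91,Sch84}: if $E=\rho^{2-n}\int_{B_\rho}|Du|^2$ is smaller than a constant depending on $n$ and $k$, then $u$ is smooth in $B_{\rho/2}$ and $\rho^2|Du|^2\le CE$ there.

The second is the monotonicity formula \cite{Pri83}. Write $u(t)=u(e^t\,\cdot)|_S$, denote $\partial_t$ by a dot, and put
\[
 W(t)=e^{(2-n)t}\int_{B_{e^t}}|Du|^2-\int_{B_1}|D\Phi|^2 .
\]
Then $W$ is locally absolutely continuous, and for almost every $t$,
\begin{equation}\label{eq:mono}
 \dot W=2\norm{\dot u}^2,\qquad (n-2)W=\int_S\big(|\nabla u|^2-V_0\big)-\norm{\dot u}^2 .
\end{equation}

Fix $\eta\in C_0^\infty(-1,1)$ with $\int\eta^2=1$. Set $\chi=\eta^2$ and $\tilde\chi=(n-2)\chi-\dot\chi$, so that $|\tilde\chi|\le C|\eta|$. Double integrals are taken over $\R\times S$. The harmonic map equation reads
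\[
 \ddot u+(n-2)\dot u+\Delta_Su+Vu=0,\qquad V=|\dot u|^2+|\nabla u|^2 .
\]
Hence, for $Z\in H^1\cap L^\infty(S,\R^{k+1})$,
\begin{equation}\label{eq:weak}
 \iint\chi\,(\nabla u\cdot\nabla Z-Vu\cdot Z)=\cF(Z),
 \qquad\text{where }\ \cF(Z):=\iint\tilde\chi\,\dot u\cdot Z .
\end{equation}

Consider the vector field $\xi=\nabla(s^2/2)=((1-s^2)x,-s^2y)$ on $S$. It satisfies $\nabla\xi(v,v)=|v_x|^2-s^2|v|^2$, $\dv\xi=j-ns^2$ and $\partial_\xi\Phi=0$. Let
\[
 h=j-2-(n-2)s^2 .
\]
In cylindrical coordinates the energy is $\iint e^{(n-2)t}V$. Its stationarity along the field $e^{(2-n)t}\chi(t)\xi$ gives
\begin{equation}\label{eq:poho}
 \iint\chi\,\big(h|\nabla u|^2+2|\nabla_yu|^2\big)
 =-\iint\chi\,|\dot u|^2\dv\xi-2\iint\tilde\chi\,\dot u\cdot\partial_\xi u .
\end{equation}

\subsection{Two quadratic forms}
For scalar or vector-valued $f\in H^1(S)$, define
\[
 q(f)=\int_S|\nabla f|^2-V_0|f|^2,\qquad
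 P(f)=\int_Sh\,\big(|\nabla f|^2-V_0|f|^2\big)+2|\nabla_yf|^2 .
\]
We use the same letters for the associated symmetric bilinear forms. Hardy's inequality in the variable $x\in\R^j$, applied to $f$ times a radial cutoff, yields
\begin{equation}\label{eq:hardy}
 \frac{(j-2)^2}{4}\int_S\frac{|f|^2}{s^2}\le\norm{\nabla f}^2+C\norm f^2 .
\end{equation}
Thus $q$ and $P$ are continuous on $H^1(S)$, and multiplication by a component of $\Phi$ is bounded on $H^1(S)$. Since $-\Delta_S\Phi=V_0\Phi$ on $\{s>0\}$, we have $q(\Phi,\cdot)=0$.

\begin{lemma}\label{lem:exact}
If $v\in H^1(S,\Sph^k)$, then
\[
 \int_S|\nabla v|^2-V_0=q(v-\Phi),\qquad
 \int_Sh|\nabla v|^2+2|\nabla_yv|^2=P(v-\Phi).
\]
\end{lemma}

\begin{proof}
The first integral equals $q(v)=q(v-\Phi)$. For the second, put $d=v-\Phi$. A computation gives $\dv(V_0\xi)=hV_0$, and $|V_0\xi|\le C/s$, so $\int_ShV_0=0$. As $\nabla h$ is parallel to $\xi$,
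\[
 2\int_Sh\,\nabla\Phi\cdot\nabla d=2\int_S\nabla\Phi\cdot\nabla(hd)
 =2\int_ShV_0\,\Phi\cdot d=-\int_ShV_0|d|^2 .
\]
It remains to expand $|\nabla v|^2$ and to use $\nabla_y\Phi=0$.
\end{proof}

\begin{lemma}\label{lem:coercive}
There is $s_0>0$ such that, for all $f\in H^1(S)$,
\[
 c\norm f_{H^1}^2\le q(f)+C\norm f^2,\qquad
 c\norm f_{H^1}^2\le P(f)+C\norm f^2+C\int_{\{s\ge s_0\}}|\nabla f|^2 .
\]
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:hardy}, because $j-1<(j-2)^2/4$ for $j\ge7$. Choose $s_0$ so that $h>0$ on $\{s\le2s_0\}$. Let $\beta$ be a smooth cutoff supported in that set and equal to $1$ on $\{s\le s_0\}$. For the smooth function $m=\beta\sqrt h$ we have
\[
 q(mf)=\int_Sm^2\big(|\nabla f|^2-V_0|f|^2\big)-m(\Delta_Sm)|f|^2 .
\]
Therefore $q(mf)\le P(f)+C\norm f^2+C\int_{\{s\ge s_0\}}|\nabla f|^2$. Now apply the first inequality to $mf$.
\end{proof}

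Together with \eqref{eq:mono}, these lemmas show that for every $\Psi\in\cO$ and almost every $t$,
\begin{equation}\label{eq:L2H1}
 \norm{u(t)-\Psi}_{H^1}^2\le C\big(|W(t)|+\norm{\dot u(t)}^2+\norm{u(t)-\Psi}^2\big).
\end{equation}

\subsection{Jacobi fields}
Let $\cT=\{Z\in H^1(S,\R^{k+1}):Z\cdot\Phi=0\}$, and let $\cK$ be the null space of $q|_{\cT}$. The group $G$ acts orthogonally on $L^2(S,\R^{k+1})$, and orbits of $H^1$ functions are of class $C^1$. Let $\cR$ be the tangent space of $\cO$ at $\Phi$. Finally, let $\cN$ be the space of the fields \eqref{eq:phi} if $j=7$ and $k\ge7$, and let $\cN=\{0\}$ otherwise. We denote by $\Pi$ the orthogonal projection onto $\cN$.

The index of the scalar form $q$ was computed by separation of variables in \cite[Theorem~1.8]{Vin25}. We need the null space, including its tangential part.

\begin{lemma}\label{lem:kernel}
There is an $L^2$-orthogonal decomposition $\cK=\cR\oplus\cN$. If $j=7$ and $l=1$, then $q$ has index one on the scalar functions which are $O(7)$-invariant and even in $y$.
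\end{lemma}

\begin{proof}
For $\mu\ge-(j-1)$, consider $A_\mu=-\Delta_S+\mu s^{-2}$ on $O(j)$-invariant functions, with form domain in $H^1(S)$. Let $\gamma>-(j-2)/2$ solve $\gamma(\gamma+j-2)=\mu$. If $p(y)$ is a homogeneous polynomial of degree $m$, then $s^\gamma p\in H^1(S)$ and
\[
 A_\mu(s^\gamma p)=(\gamma+m)(\gamma+m+n-2)\,s^\gamma p-s^\gamma\Delta p .
\]
By the Weierstrass theorem, these functions span a dense subspace of the invariant $L^2$ functions. The action is triangular with respect to $m$. Hence the eigenvalues of $A_\mu$ are the numbers $(\gamma+m)(\gamma+m+n-2)$, $m\ge0$, and their multiplicities are the dimensions of the spaces of homogeneous polynomials. In particular, zero is an eigenvalue exactly when $-\gamma$ is a nonnegative integer. Taking $\gamma=-2$ and even $m$ proves the second assertion.

Now expand $Z\in\cK$ in eigenfields of the Jacobi operator of the inclusion $\Sph^{j-1}\subset\Sph^k$. The coefficient of an eigenfield with eigenvalue $\mu$ lies in $\ker A_\mu$. On normal fields the eigenvalues are $i(i+j-2)-(j-1)$, $i\ge0$. On tangent fields the operator is the Hodge Laplacian minus $2(j-2)$. Its eigenvalues there are $i(i+j-2)-2(j-2)$ and $(i+1)(i+j-3)-2(j-2)$, $i\ge1$. Only three of these values are nonpositive.
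\begin{itemize}
 \item The value $\mu=0$ belongs to Killing fields and to linear normal fields. Here $\gamma=0$, and we obtain the rotations of the target.
 \item The value $\mu=-(j-3)$ belongs to gradients of linear functions. Here $\gamma=-1$, and we obtain the fields $y_b\partial_{x_a}\Phi$, which are rotations of the domain.
 \item The value $\mu=-(j-1)$ belongs to constant normal fields. If $j\ge8$, then $-2<\gamma<-1$ and there is no kernel. If $j=7$, then $\gamma=-2$. Direct differentiation shows that the fields \eqref{eq:phi} lie in the kernel, and they fill it by the dimension count.
\end{itemize}
Fields with different $\mu$ are orthogonal.
\end{proof}

\begin{lemma}\label{lem:gap}
For every $\sigma>0$ there are finitely many fields $Z_i\in\cT\cap C_0^\infty(\{s>0\})$ such that
\[
 \norm g\le\sigma\norm g_{H^1}+\sum_i|q(g,Z_i)|\qquad\text{for all }g\in\cT,\ g\perp\cK .
\]
\end{lemma}

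\begin{proof}
The projection $Z\mapsto Z-(Z\cdot\Phi)\Phi$ is bounded on $H^1$. Hence $\cT$ contains a dense sequence $Y_i\in C_0^\infty(\{s>0\})$. Suppose that the inequality fails for the fields $NY_1,\dots,NY_N$, for every $N$. We obtain $g_N\in\cT$ with $g_N\perp\cK$, $\norm{g_N}=1$, $\norm{g_N}_{H^1}\le1/\sigma$, and $q(g_N,Y_i)\to0$ for each $i$. By Rellich's theorem, a weak limit has norm one. It lies in $\cK$ and is orthogonal to $\cK$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:resonant}
Let $\varphi=\varphi_p\in\cN$, $\tau=\norm\varphi$ and $b=\Delta p/6$. Then
\begin{equation}\label{eq:phibound}
 |b|\le C\tau,\qquad|\varphi|\le C\tau s^{-2},\qquad|\nabla\varphi|\le C\tau s^{-3},\qquad\norm\varphi_{H^1}\le C\tau .
\end{equation}
Moreover, the following hold for $f\in H^1(S,\R^{k+1})$:
\begin{enumerate}
 \item[(a)] $q(\varphi,f)=0$, $\partial_\xi\varphi=-2\varphi-2b$, and $P(\varphi+f)=P(f)+4q(f,b)$;
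 \item[(b)] if $|\varphi+f|\le2$ and $\tau\le c$, then $\norm f_{H^1}^2\ge c\,\tau^{5/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $j=7$. The bounds \eqref{eq:phibound} hold because all norms on the space of polynomials $p$ are equivalent.

(a) Each component of $\varphi$ lies in $\ker A_{-6}$, so $q(\varphi,\cdot)=0$. Next, $\partial_\xi\varphi=x\cdot\nabla_x\varphi=-2p/s^2=-2\varphi-2b$. For $g\in C_0^\infty(\{s>0\})$, integration by parts and $\dv(V_0\xi)=hV_0$ give $P(g)=-2q(g,\partial_\xi g)$. By polarization, for $f\in C_0^\infty(\{s>0\})$,
\[
 P(\varphi,f)=-q(\partial_\xi\varphi,f)-q(\varphi,\partial_\xi f)=2q(b,f).
\]
The equality of the outer terms extends to $H^1$ by density. In particular $P(\varphi)=0$, and (a) follows.

(b) We have $|p|\ge c\tau$ on a subset of $\Sph^{l-1}$ of measure at least $c$, namely near a maximum point of $|p|$. Suppose that $y/|y|$ lies in this subset and $s\le c_1\sqrt\tau$, where $c_1$ is small. Then $|\varphi|\ge4$, and so $|f|\ge2$. By \eqref{eq:hardy},
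\[
 C\norm f_{H^1}^2\ge\int_S\frac{|f|^2}{s^2}\ge c\int_0^{c_1\sqrt\tau}s^4\,ds\ge c\,\tau^{5/2}. \qedhere
\]
\end{proof}

For $\Psi=R\Phi$ with $R\in G$, the space $R\cN$ depends only on $\Psi$, by Lemma~\ref{lem:kernel}. We will need to compare these spaces for nearby $\Psi$.

\begin{lemma}\label{lem:rotate}
Let $\norm{g-\Phi}\le\beta\le c$, and let $\Psi\in\cO$ be a nearest point to $g$. Then $\Psi=R\Phi$ for some $R\in G$ such that $\norm{R\psi-\psi}\le C\beta\norm\psi$ for all $\psi\in\cN$. The norm of the projection of $g-\Psi$ onto $R\cN$ differs from $\norm{\Pi g}$ by at most $C\beta^2$.
\end{lemma}

\begin{proof}
The orbit map embeds the quotient of $G$ by the stabilizer of $\Phi$ as a compact $C^1$ submanifold of $L^2$. Since $\norm{\Psi-\Phi}\le2\beta$, we can take $R=e^X$ with $|X|\le C\beta$. The first claim follows from $\cN\subset H^1$. If $\psi\in\cN$ has norm one, then $X\Phi\perp\psi$, so
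\[
 \langle R\Phi,\psi\rangle=\int_0^1\langle X\Phi,e^{-\sigma X}\psi-\psi\rangle\,d\sigma=O(\beta^2).
\]
Hence $\langle g-\Psi,R\psi\rangle=\langle g,\psi\rangle-\langle R\Phi,\psi\rangle+\langle g-\Psi,R\psi-\psi\rangle=\langle g,\psi\rangle+O(\beta^2)$.
\end{proof}

\section{A \L ojasiewicz inequality}

\subsection{Estimates on one annulus}
Let $u\in H^1(B_{e^2},\Sph^k)$ be a stationary harmonic map. Define
\[
 \bar u=\int\chi u\,dt,\qquad\overline W=\int\chi W\,dt,\qquad\eps=\dist_{L^2}(\bar u,\cO),
\]
\[
 \delta^2=\int_{-2}^2\norm{\dot u}^2dt=\tfrac12\big(W(2)-W(-2)\big).
\]
Then
\begin{equation}\label{eq:osc}
 W(-2)\le\overline W\le W(2),\qquad\norm{u(t)-\bar u}\le2\delta\quad\text{for }|t|<2 .
\end{equation}
Choose a point of $\cO$ nearest to $\bar u$. After acting by $G$, we may assume that it is $\Phi$, so that $\bar u-\Phi\perp\cR$. Put
\[
 d=u-\Phi,\qquad\varphi=\Pi\bar u,\qquad f=d-\varphi,\qquad
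 \tau=\norm\varphi,\qquad F^2=\int\chi\norm{f(t)}_{H^1}^2dt .
\]
The average $\bar f=\int\chi f\,dt$ is orthogonal to $\cK$, and $\tau\le\eps\le\tau+F$.

\begin{proposition}\label{prop:key}
There is $\eps_0>0$ such that, whenever
\begin{equation}\label{eq:small}
 \eps+|W(-2)|+|W(2)|\le\eps_0,
\end{equation}
the following estimates hold:
\begin{enumerate}
 \item[(a)] $\tau^{5/2}\le CF^2$ and $cF^2-C\delta^2\le\overline W\le CF^2$;
 \item[(b)] $F^2\le C\delta^{5/3}$;
 \item[(c)] $|\cF(\psi)|\le C(F+\delta)^{6/5}\norm\psi$ for all $\psi\in\cN$, and $F^2\le C(\delta^2+\tau^{5/2})$.
\end{enumerate}
\end{proposition}

\begin{remark}
If $u$ is homogeneous, then $\delta=0$, and hence $\eps=0$. Thus every homogeneous stationary map that is $H^1$-close to $\Phi$ belongs to $\cO$. In this sense no nonzero field \eqref{eq:phi} is integrable.
\end{remark}

\subsection{Proof of Proposition~\ref{prop:key}}
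By \eqref{eq:L2H1} and \eqref{eq:osc}, the norm of $d$ in $H^1((-2,2)\times S)$ is at most $C\sqrt{\eps_0}$. The same bound therefore holds for $\delta$, $\tau$ and $F$. Since $|d|\le2$, Lemma~\ref{lem:resonant}(b) applies for almost every $t$ and gives
\begin{equation}\label{eq:neck}
 \tau\le CF^{4/5}.
\end{equation}

We have $V-V_0=|\dot u|^2+2\nabla\Phi\cdot\nabla d+|\nabla d|^2$. From $|d|\le2$ and \eqref{eq:phibound} we obtain
\begin{equation}\label{eq:nonlinear}
 |V-V_0|\,|d|\le C\Big(|\dot u|^2+|\nabla f|^2+\frac{|f|^2}{s^2}+\frac{\tau^2}{s^6}\Big).
\end{equation}
By \eqref{eq:hardy}, the integral of the right side against $\chi$ is at most $C(\delta^2+F^2+\tau^2)$. If $Z\in\cT$ is bounded, then $u\cdot Z=d\cdot Z$ and $q(\bar u,Z)=q(\bar f,Z)$. So \eqref{eq:weak} becomes
\begin{equation}\label{eq:linear}
 q(\bar f,Z)-\cF(Z)=\iint\chi\,(V-V_0)\,d\cdot Z .
\end{equation}

\paragraph{Step 1: the $L^2$ norm of $f$.}
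Let $\kappa=1/n$, so that $\kappa<1/5$ and $H^1(S)\subset L^{2+2\kappa}(S)$. We claim that for every $\sigma>0$,
\begin{equation}\label{eq:L2}
 \norm{\bar f}\le C\sigma F+C_\sigma(\delta+F^{1+\kappa}).
\end{equation}
Write $\bar f=g+\nu\Phi$, where $g\in\cT$. Then $g\perp\cK$ and $\norm g_{H^1}\le CF$. Since $\varphi\cdot\Phi=0$, we have $\nu=-\frac12\int\chi|d|^2dt$. The inequality $|d|\le2\min\{1,\max\{|\varphi|,|f|\}\}$ implies
\[
 |d|^2\le C\big(|\varphi|^{3/2}+|f|^{1+\kappa}\big).
\]
As $\norm\varphi_{L^3}\le C\tau$, the Sobolev inequality and \eqref{eq:neck} give
\[
 \norm\nu\le C(\tau^{3/2}+F^{1+\kappa})\le CF^{1+\kappa}.
\]
For $Z\in\cT\cap C_0^\infty(\{s>0\})$, integration by parts gives $|q(\nu\Phi,Z)|\le C_Z\norm\nu$. By \eqref{eq:nonlinear} and \eqref{eq:linear}, we also have $|q(\bar f,Z)|\le C_Z(\delta+F^2+\tau^2)$. Using \eqref{eq:neck} again, we find $|q(g,Z)|\le C_Z(\delta+F^{1+\kappa})$. Lemma~\ref{lem:gap} now proves \eqref{eq:L2}.

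\paragraph{Step 2: the gradient of $f$ away from the singular set.}
Let $U=\{|t|<3/2,\ s>s_0/2\}$. The map $\Phi$ is smooth near $\overline U$, and $d$ is small in $H^1$. Hence the small energy theorem applies on balls of a fixed small radius. It shows that $u$ is smooth in $U$, with $|\dot u|+|\nabla u|\le C$. In $U$,
\[
 \ddot f+(n-2)\dot f+\Delta_Sf+V_0f=-(V-V_0)u .
\]
Since $\Phi$ and $\varphi$ take values in orthogonal subspaces, $\nabla\Phi\cdot\nabla\varphi=0$. It follows that $|V-V_0|\le C(|\dot f|+|\nabla f|+\tau^2)$ in $U$. Caccioppoli's inequality and \eqref{eq:osc} yield
\begin{equation}\label{eq:cacc}
 \iint_{\{s\ge s_0\}}\chi\,|\nabla f|^2\le C\int_U\big(|f|^2+\tau^4\big)\le C\big(\norm{\bar f}^2+\delta^2+\tau^4\big).
\end{equation}

\paragraph{Step 3: stationarity.}
By Lemma~\ref{lem:exact}, the left side of \eqref{eq:poho} equals $\int\chi P(\varphi+f)\,dt$. Lemma~\ref{lem:resonant}(a) gives $\partial_\xi u=\partial_\xi f-2\varphi-2b$, and turns \eqref{eq:poho} into
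\[
 \int\chi P(f)\,dt=4\cF(\varphi)-4\big(q(\bar f,b)-\cF(b)\big)
 -2\iint\tilde\chi\,\dot u\cdot\partial_\xi f-\iint\chi\,|\dot u|^2\dv\xi .
\]
The constant field $b$ belongs to $\cT$, so the second term on the right is controlled by \eqref{eq:nonlinear} and \eqref{eq:linear}. For the third we use $|\tilde\chi|\le C|\eta|$. Thus
\[
 \int\chi P(f)\,dt\le4|\cF(\varphi)|+C\big(\delta^2+\delta F+\tau F^2+\tau^3\big).
\]
Combining this with Lemma~\ref{lem:coercive}, \eqref{eq:L2} and \eqref{eq:cacc}, we get
\[
 cF^2\le4|\cF(\varphi)|+C\big(\delta F+\tau F^2+\tau^3+\sigma^2F^2\big)+C_\sigma\big(\delta^2+F^{2+2\kappa}\big).
\]
Here $\tau^3\le CF^{12/5}$ by \eqref{eq:neck}. Choosing first $\sigma$ and then $\eps_0$ small, we conclude that
\begin{equation}\label{eq:main}
 F^2\le C\big(\delta^2+|\cF(\varphi)|\big).
\end{equation}
Since $|\cF(\varphi)|\le C\delta\tau\le C\delta F^{4/5}$, Young's inequality proves (b).

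Next, \eqref{eq:mono}, Lemma~\ref{lem:exact} and $q(\varphi,\cdot)=0$ give
\[
 (n-2)\overline W=\int\chi\,\big(q(f)-\norm{\dot u}^2\big)dt .
\]
This is at most $CF^2$. By Lemma~\ref{lem:coercive}, it is at least $cF^2-C\norm{\bar f}^2-C\delta^2$. Decreasing $\sigma$ and $\eps_0$ if necessary, we obtain (a) from \eqref{eq:L2} and \eqref{eq:neck}.

\paragraph{Step 4: the estimate for $\cF$.}
If $\cN=\{0\}$, then (c) is \eqref{eq:main}. So let $j=7$, and let $\psi\in\cN$ have norm one. We may assume that $H:=F+\delta>0$. Set
\[
 \lambda=H^{2/5},\qquad\psi_\lambda=\min\{1,s^2/\lambda^2\}\,\psi .
\]
By \eqref{eq:phibound}, $|\psi_\lambda|\le C(s+\lambda)^{-2}$ and $\norm{\psi-\psi_\lambda}_{H^1}\le C\lambda^{1/2}$. We apply \eqref{eq:linear} with $Z=\psi_\lambda$ and use $q(\bar f,\psi)=0$:
\[
 \cF(\psi)=\cF(\psi-\psi_\lambda)-q(\bar f,\psi-\psi_\lambda)-\iint\chi\,(V-V_0)\,d\cdot\psi_\lambda .
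\]
Note that $\int_Ss^{-6}(s+\lambda)^{-2}\le C/\lambda$. Hence \eqref{eq:nonlinear} and \eqref{eq:neck} imply
\[
 |\cF(\psi)|\le C\big(H\lambda^{1/2}+H^2\lambda^{-2}+\tau^2\lambda^{-1}\big)\le CH^{6/5}.
\]
Now \eqref{eq:main} gives $H^2\le C(\delta^2+\tau H^{6/5})$. By Young's inequality, $H^2\le C(\delta^2+\tau^{5/2})$. This proves (c). \qed

\section{Proof of the uniqueness and of the rates}
We write $\bar u(t)$, $\eps(t)$, $\delta(t)$, $\tau(t)$, $F(t)$ and $\cF_t$ for the objects of the previous section associated with the map $u_{e^t}$. For $|t-t'|\le1$, it follows from \eqref{eq:osc} that
\begin{equation}\label{eq:step}
 \norm{\bar u(t)-\bar u(t')}\le2\delta(t).
\end{equation}

\subsection{Convergence}
We sum the \L ojasiewicz inequality in the manner of \cite{Sim83}.

\begin{proposition}\label{prop:conv}
There is $\eps_1>0$ with the following property. Let $u\in H^1(B_{e^2},\Sph^k)$ be a stationary harmonic map with $W\ge0$ and $\eps(0)+W(2)<\eps_1$. Then \eqref{eq:small} holds for $u_{e^t}$ for every $t\le0$, and
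\begin{equation}\label{eq:length}
 \norm{\bar u(t)-\bar u(-m)}\le C\,W(2-m)^{2/5}\qquad\text{for all integers }m\ge0\text{ and all }t\le-m .
\end{equation}
Furthermore, there is $\Psi\in\cO$ such that $\norm{u_\rho-\Psi}_{H^1(B_1)}\le C|\log\rho|^{-2}$ for $\rho<1/2$.
\end{proposition}

\begin{proof}
Let $w_i=W(2-i)$ and $\delta_i=\delta(-i)$, so that $2\delta_i^2=w_i-w_{i+4}$. Suppose that \eqref{eq:small} holds for all $t\in[-N,0]$. For $i\le N$, parts (a) and (b) of Proposition~\ref{prop:key} give $w_{i+4}\le C\delta_i^{5/3}$. Therefore
\begin{equation}\label{eq:loj}
 w_i\le C\delta_i^{5/3}.
\end{equation}
If $w_i>0$, it follows by concavity that
\[
 \delta_i\le Cw_i^{-3/5}(w_i-w_{i+4})\le C\big(w_i^{2/5}-w_{i+4}^{2/5}\big).
\]
If $w_i=0$, then $\delta_i=0$. Thus $\sum_{i=m}^N\delta_i\le Cw_m^{2/5}$. By \eqref{eq:step}, we have $\eps(t)\le\eps_1+C\eps_1^{2/5}$ on $[-N-1,0]$. For small $\eps_1$, induction on $N$ shows that \eqref{eq:small} holds for all $t\le0$, and \eqref{eq:length} follows.

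By \eqref{eq:loj}, $w_i-w_{i+4}\ge cw_i^{6/5}$. Hence $w_{i+4}^{-1/5}-w_i^{-1/5}\ge c$ as long as $w_{i+4}>0$, and so $w_i\le Ci^{-5}$. Consequently $\bar u(t)$ converges in $L^2$, as $t\to-\infty$, to some $\Psi$, and $\norm{\bar u(t)-\Psi}\le C|t|^{-2}$. We have $\Psi\in\cO$, because $\eps\le\tau+F\le C\delta^{2/3}\to0$. By \eqref{eq:osc} and \eqref{eq:L2H1},
\begin{equation}\label{eq:annuli}
 \int_{t-1}^t\big(\norm{u-\Psi}_{H^1}^2+\norm{\dot u}^2\big)
 \le C\big(|W(t-2)|+|W(t+2)|+\norm{\bar u(t)-\Psi}^2\big).
\end{equation}
The right side is at most $C|t|^{-4}$. The annuli that make up $B_\rho$ enter $\norm{u_\rho-\Psi}_{H^1(B_1)}^2$ with geometrically decreasing weights, so summation gives the last claim.
\end{proof}

\subsection{The two rates}
\begin{proposition}\label{prop:rates}
Let $u$ and $\Psi$ be as in Proposition~\ref{prop:conv}, with $\eps_1$ sufficiently small. Put $w_i=W(2-4i)$ and $\tau_i=\tau(-4i)$.
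\begin{enumerate}
 \item[(a)] If $w_i\ge\tau_i^{9/5}$ for all $i\ge0$, then $\norm{u_\rho-\Psi}_{H^1(B_1)}\le C\rho^\alpha$ for $\rho<1$.
 \item[(b)] If $w_i<\tau_i^{9/5}$ for some $i\ge0$, then $\norm{u_\rho-\Psi}_{L^2(B_1)}\ge c_u|\log\rho|^{-2}$ for small $\rho$, where $c_u>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that, for some constant $\vartheta<1$,
\begin{equation}\label{eq:system}
 w_{i+1}\le\vartheta w_i+C\tau_i^{5/2},\qquad|\tau_{i+1}-\tau_i|\le Cw_i^{3/5}.
\end{equation}
Parts (a) and (c) of Proposition~\ref{prop:key} give $w_{i+1}\le C(w_i-w_{i+1}+\tau_i^{5/2})$. This is the first inequality.

For the second, fix $i$, write $w=w_i$, and rotate so that $\Phi$ is nearest to $\bar u(-4i)$. Let $t\le-4i$. Since $W\ge0$, Proposition~\ref{prop:key}(a) gives $F(t)^2+\delta(t)^2\le Cw$ and $\eps(t)\le Cw^{2/5}$. By \eqref{eq:length}, $\norm{\bar u(t)-\Phi}\le Cw^{2/5}$. Let $R_t$ be the rotation provided by Lemma~\ref{lem:rotate} for $g=\bar u(t)$, and set $a(t)=\Pi\bar u(t)$. Then
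\begin{equation}\label{eq:tau-a}
 \big|\tau(t)-\norm{a(t)}\big|\le Cw^{4/5}.
\end{equation}
For $\psi\in\cN$ of norm one, the definition of $\cF_t$ and Proposition~\ref{prop:key}(c) give
\[
 \langle\ddot a+(n-2)\dot a,\psi\rangle=\cF_t(\psi)
 =\cF_t(R_t\psi)+O\big(\delta(t)w^{2/5}\big)=O(w^{3/5}).
\]
As $\dot a$ is bounded, we can multiply by $e^{(n-2)t}$ and integrate from $-\infty$. This yields $\norm{\dot a(t)}\le Cw^{3/5}$ for $t\le-4i$. Together with \eqref{eq:tau-a}, it proves \eqref{eq:system}.

(a) In this case $\tau_i^{5/2}\le w_i^{25/18}$. For small $\eps_1$ we get $w_{i+1}\le\frac{1+\vartheta}2w_i$. Thus $W(t)$ and $\delta(t)$ decay exponentially. By \eqref{eq:step}, so does $\norm{\bar u(t)-\Psi}$, and we conclude by \eqref{eq:annuli}.

(b) All the $\tau_i$ are at most $C\eps_1^{2/5}$. If $w_i<\tau_i^{9/5}$, then $\tau_i>0$, and \eqref{eq:system} gives
\[
 \Big|\frac{\tau_{i+1}}{\tau_i}-1\Big|\le C\tau_i^{2/25},\qquad
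 w_{i+1}\le\big(\vartheta+C\tau_i^{7/10}\big)\tau_i^{9/5}<\tau_{i+1}^{9/5}.
\]
So these relations persist for all larger $i$. The ratios $z_i=w_i\tau_i^{-5/2}$ then satisfy $z_{i+1}\le\frac{1+\vartheta}2z_i+C$, and hence they are bounded. Returning to \eqref{eq:system}, we find $|\tau_{i+1}-\tau_i|\le C_u\tau_i^{3/2}$. Therefore $\tau_{i+1}^{-1/2}-\tau_i^{-1/2}\le C_u$, and $\tau_i\ge c_ui^{-2}$ for large $i$. Given a small $\rho$, choose $i$ with $\log\rho-6<-4i<\log\rho-1$. Then
\[
 \tau_i\le\eps(-4i)\le\norm{\bar u(-4i)-\Psi}\le C\norm{u_\rho-\Psi}_{L^2(B_1)}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The convergence $u_{\rho_i}\to\Phi$ and monotonicity imply that $W\ge0$ and that $W(t)\to0$ as $t\to-\infty$. For large $i$, the map $u_{\rho_i/e^2}$ therefore satisfies the hypotheses of Propositions~\ref{prop:conv} and~\ref{prop:rates}. The limit $\Psi$ must equal $\Phi$. Case (a) of Proposition~\ref{prop:rates} gives (i). Case (b) requires $\cN\ne\{0\}$, that is, $j=7$ and $k\ge7$, and it gives (ii). \qed

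\subsection{Proof of Corollary~\ref{cor:C1}}
Let $z_0\in\Sigma$. For a suitable $\rho_0>0$, the inequality $\eps(0)+W(2)<\eps_1$ holds for $u(z_0+\rho_0\,\cdot)$. By continuity of translations in $H^1$, it holds for $u(z+\rho_0\,\cdot)$ for all $z$ in a closed ball $B$ about $z_0$. Let $K\subset B$ be the set where the energy density of $u$ is at least that of $\Phi$ at the origin. It is compact, because the density is upper semicontinuous. By Proposition~\ref{prop:conv}, $K=\Sigma\cap B$, and $u(z+\rho\,\cdot)$ converges to some $\Psi_z\in\cO$ uniformly in $z\in K$. Let $L_z$ be the singular $l$-plane of $\Psi_z$.

For distinct $z,z'\in K$, put $\rho=4|z'-z|$ and $a=(z'-z)/\rho$. Then $\Psi_z-\Psi_{z'}(\cdot-a)$ tends to zero in $L^2(B_{1/2})$, uniformly as $\rho\to0$. If $\Psi,\Psi'\in\cO$ satisfy $\Psi=\Psi'(\cdot-a)$ on $B_{1/2}$, their singular planes coincide and contain $a$. By compactness of $\cO$, it follows that $L_z$ is continuous in $z$, and that $\dist(z'-z,L_z)=o(|z'-z|)$ uniformly on $K$.

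After shrinking $B$, the set $K$ is thus a graph over a compact subset of $L_{z_0}$. The graphing function has a uniform first order Taylor expansion with continuous derivative. Whitney's theorem \cite{Whi34} extends it to a $C^1$ function on $L_{z_0}$. \qed

\subsection{Proof of Theorem~\ref{thm:infinity}}
Now $W\le0$, and $W(t)\to0$ as $t\to\infty$. After rescaling, we may assume that $\eps(0)+|W(-2)|$ is as small as we wish. Put $w_i=-W(i-2)$, so that $2\delta(i)^2=w_i-w_{i+4}$. As long as \eqref{eq:small} holds at $t=i$, the lower bound for $\overline W$ in Proposition~\ref{prop:key}(a) gives
\[
 w_{i+4}\le C(w_i-w_{i+4}).
\]
Hence $w_i$ decays geometrically and $\sum\delta(i)\le Cw_0^{1/2}$. By \eqref{eq:step} and induction, \eqref{eq:small} holds for all $i\ge0$. So $\bar u(t)$ converges exponentially as $t\to\infty$, and its limit must be $\Phi$. It remains to sum \eqref{eq:annuli} over the annuli between $B_1$ and $B_\rho$. The ball $B_1$ contributes $O(\rho^{2-n})$ to $\norm{u_\rho-\Phi}^2_{H^1(B_1)}$. \qed

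\section{Harmonic maps with logarithmic convergence}
In this section $j=k=7$, $l=1$ and $r=|x|$.

\subsection{Equivariant maps}
For $v\in H^1(B_1)$, consider the map
\[
 u[v]=\Big(\frac xr\cos v,\ \sin v\Big).
\]
Its energy is $\int_{B_1}|D\Phi|^2+J(v)$, where
\[
 J(v)=\int_{B_1}|Dv|^2-\frac{6\sin^2v}{r^2}.
\]
Hardy's inequality gives $6\int\zeta^2/r^2\le\frac{24}{25}\int|D\zeta|^2$ for $\zeta\in H^1_0(B_1)$. Since $|(\sin^2)''|\le2$, the functional $J$ is strictly convex and coercive on every class $g+H_0^1(B_1)$. Its unique minimizer $v$ solves
\begin{equation}\label{eq:v}
 \Delta v+\frac{3\sin2v}{r^2}=0 .
\end{equation}
The difference $\zeta$ of two solutions satisfies $\Delta\zeta+m\zeta/r^2=0$ with $|m|\le6$. Testing this equation and using Hardy's inequality again, we get
\begin{equation}\label{eq:stability}
\begin{gathered}
 \norm{v-v'}_{H^1(B_1)}\le C\norm{g-g'}_{H^1(B_1)},\\
 \norm{v-v'}_{H^1(B_{1/2})}\le C\norm{v-v'}_{L^2(B_1)} .
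\end{gathered}
\end{equation}
Let $\Gamma=O(7)\times O(1)$, acting on $\R^7\times\R$.

\begin{lemma}\label{lem:equiv}
Let $g$ be $\Gamma$-invariant with $|g|\le\pi/2$, and let $v$ be the corresponding minimizer. Then $u=u[v]$ is a stationary harmonic map. Either $\Phi$ is a tangent map of $u$ at $0$, or $u$ is smooth near $0$ and $u(0)=\pm e_8$.
\end{lemma}

\begin{proof}
By uniqueness and truncation, $v$ is $\Gamma$-invariant and $|v|\le\pi/2$. Equation \eqref{eq:v} says that $u$ is harmonic on $\{r>0\}$. The axis has zero capacity, so $u$ is weakly harmonic. The left side of \eqref{eq:stationary} does not change when $Y$ is averaged over $\Gamma$. The flow of an invariant field preserves $x/r$, and so it preserves the class of maps $u[v]$. Thus \eqref{eq:stationary} follows from the minimality of $v$.

By the second estimate in \eqref{eq:stability} and Rellich's theorem, a sequence of rescalings $v(\rho_i\,\cdot)$, $\rho_i\to0$, converges strongly in $H^1_{loc}$ to some $v_0$. Then $u[v_0]$ is a tangent map, and $v_0$ is homogeneous by \eqref{eq:mono}. On $S$ it solves $-\Delta_Sv_0=3s^{-2}\sin2v_0$.

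Suppose that $v_0$ changes sign. Since $\sin2a<2a$ for $a>0$, testing the equation with $v_0^\pm$ gives $q(v_0^\pm)<0$. Also $q(v_0^+,v_0^-)=0$, and this contradicts Lemma~\ref{lem:kernel}. So $v_0$ has one sign. Integrating the equation over $S$ shows that $\sin2v_0=0$, and hence $v_0$ is one of the constants $0,\pm\pi/2$. In the first case the tangent map is $\Phi$. In the other two it is the constant $\pm e_8$, and the small energy theorem applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}
Let $\varphi_0=y^2/r^2-1/3$, so that $\cN$ is spanned by $\varphi_0e_8$. For $\mu\in[-1,1]$, the function $\ell_\mu=\varphi_0+\mu r^{-2}$ belongs to $H^1(B_1)$ and solves $\Delta\ell+6\ell/r^2=0$. For $\lambda>0$, let $v_{\lambda,\mu}$ be the minimizer with $g=\arctan(\lambda\ell_\mu)$. By \eqref{eq:stability}, it depends continuously on $\mu$ in $H^1$, and $\norm{v_{\lambda,\mu}}_{H^1}\le C\lambda$.

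Fix $\lambda$. Let $M_\pm$ be the set of $\mu$ for which $u[v_{\lambda,\mu}]$ is smooth near $0$ and takes the value $\pm e_8$ there. These sets are disjoint, and they are open by the small energy theorem. We have $\ell_1>0>\ell_{-1}$ in $B_1$. Since $J(|v|)=J(v)$, uniqueness gives $v_{\lambda,1}\ge0\ge v_{\lambda,-1}$. Thus $1\notin M_-$ and $-1\notin M_+$. As $[-1,1]$ is connected, there is $\mu(\lambda)\notin M_+\cup M_-$. Write $v_\lambda=v_{\lambda,\mu(\lambda)}$. By Lemma~\ref{lem:equiv}, $\Phi$ is a tangent map of $u[v_\lambda]$ at $0$.

Let $\lambda\to0$ along a sequence for which $\mu(\lambda)\to\mu_0$ and $v_\lambda/\lambda$ converges weakly in $H^1$. The limit solves the linearized equation and has the boundary values of $\ell_{\mu_0}$. By Hardy's inequality, it equals $\ell_{\mu_0}$. Hence $\lambda^{-1}\sin v_\lambda\to\ell_{\mu_0}$ in $L^2(B_1)$.

Now set $u=u[v_\lambda](e^{-2}\,\cdot)$, which is defined on $B_{e^2}$. For this map,
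\[
 0\le W\le W(2)=J(v_\lambda)\le C\lambda^2,\qquad\norm{\bar u(0)-\Phi}\le C\lambda .
\]
The functions $s^{-2}$ and $\varphi_0$ are eigenfunctions of $A_{-6}$ with different eigenvalues, so they are orthogonal on $S$. It follows that $\lambda^{-1}\norm{\Pi\bar u(0)}\to\norm{\varphi_0}>0$. By Lemma~\ref{lem:rotate}, $\tau(0)\ge c\lambda$ for small $\lambda$ in the sequence. Therefore $W(2)<\tau(0)^{9/5}$ once $\lambda$ is small enough. Proposition~\ref{prop:rates}(b) shows that $u$ satisfies alternative (ii).

For general $l\ge1$ and $k\ge7$, extend $u$ constantly in the remaining $y$-variables and compose it with the inclusion $\Sph^7\subset\Sph^k$. The resulting map is stationary and has the tangent map $\Phi$. It violates (i), so it satisfies (ii). \qed

\end{document}
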